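\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathscr L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}

\title[Compact hyperbolic complex spaces]
{Compact Hyperbolic Complex Spaces:\\
Algebraicity, General Type, and Compactifications}
\author{Claude}
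\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A reduced irreducible compact complex space without entire curves is
Moishezon. We prove this with no restriction on the singularities and no
K\"ahler or Fujiki hypothesis. Together with a theorem of Qin and Tian
for Fujiki's class, it shows that every such space is of general type,
as Kobayashi and Ochiai predicted in 1975. More generally, an irreducible
compact complex space is Moishezon as soon as one nonempty Zariski open
subset is hyperbolically embedded in it. The proof produces a big line
bundle on a resolution, with an explicit lower bound for its volume.
For singular spaces the conclusion cannot be improved to projectivity.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A compact complex space is \emph{hyperbolic} if it receives no
nonconstant holomorphic map from $\C$. By Brody's theorem this agrees with
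hyperbolicity in the sense of Kobayashi \cite{Brody}, \cite[\S3.6]{Kob}.
Kobayashi's canonical ampleness conjecture concerns the smooth case. For
singular spaces, Kobayashi and Ochiai predicted that every reduced
irreducible compact hyperbolic space is of \emph{general type}, meaning
that a resolution has big canonical bundle \cite[\S1, p.~7]{KO}.

This prediction contains an algebraicity statement. A space of general
type is \emph{Moishezon}: the transcendence degree of its field of
meromorphic functions equals its dimension. Hyperbolicity, on the other
hand, does not obviously provide a single meromorphic function.
All complex spaces below are reduced and of positive dimension.

\subsection{Algebraicity and general type}
OpenAI proved canonical ampleness for compact hyperbolic K\"ahler
manifolds by varying extremal discs \cite{OAI}; see also \cite{LSWZ}.
Qin and Tian replaced the K\"ahler metric by a plurinegative current with
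small Lelong level sets \cite[Theorem~A]{QT1}, and later treated all
compact hyperbolic manifolds \cite[Theorem~A]{QT2}. For singular spaces
they obtained general type under the additional assumption that the space
lies in Fujiki's class $\mathcal C$ \cite[Theorem~B]{QT2}. That proof
uses a K\"ahler metric on a resolution to control the discs which
degenerate into the exceptional set. Our first theorem removes the
assumption.

\begin{maintheorem}\label{thm:A}
Every irreducible compact hyperbolic complex space is Moishezon and of
general type.
\end{maintheorem}

The new assertion is that the space is Moishezon. It then belongs to
class $\mathcal C$, and general type follows from \cite[Theorem~B]{QT2}.
By Artin's theorem \cite[Theorem~7.3]{Artin}, the space is the
analytification of a proper algebraic space. Conversely, every
irreducible compact complex space which is not algebraic in this sense
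contains an entire curve.

\begin{maincorollary}\label{cor:1}
Let $Z$ be an irreducible compact complex space.
\begin{enumerate}
\item If $Z$ has a generically finite holomorphic map onto its image in
a Kobayashi hyperbolic complex space, then $Z$ is Moishezon and of general
type. In particular, this holds for every irreducible compact analytic
subset of a hyperbolic complex space.
\item $Z$ is Moishezon if and only if it is the image of an irreducible
compact hyperbolic space under a holomorphic map.
\end{enumerate}
\end{maincorollary}

Part (1) is the forward implication of Lang's conjecture
\cite[Conjecture~5.6]{Lang}, now for arbitrary complex spaces. Compact
hyperbolic manifolds are projective \cite{QT2}, but normal hyperbolic
surfaces need not be (Proposition~\ref{prop:sharp}).

\subsection{Hyperbolic compactifications}
Let $\omega$ be a Hermitian form on a compact complex space $Y$. An open
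set $U\subset Y$ is \emph{hyperbolically embedded} if, after multiplying
$\omega$ by a positive constant,
\begin{equation}\label{eq:embedded}
 |f'(0)|_\omega\le1\qquad\text{for every holomorphic map }f:\D\to U.
\end{equation}
See \cite[\S3.3]{Kob} for equivalent definitions. For $U=Y$ this is
hyperbolicity of $Y$. We deduce Theorem~\ref{thm:A} from the following
result, in which $Y$ itself may contain rational curves or tori.

\begin{maintheorem}\label{thm:B}
Let $Y$ be an irreducible compact complex space. If the complement of
some proper closed analytic subset is hyperbolically embedded in $Y$,
then $Y$ is Moishezon.
\end{maintheorem}

More precisely, we find a resolution $X\to Y$ and an effective divisor
$D$ on $X$ for which $K_X+nD$ is big, where $n=\dim Y$. A lower bound for
its volume is given in \eqref{eq:volume}. Theorem~\ref{thm:B} also has
consequences for smooth $Y$.

\begin{maincorollary}\label{cor:2}
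A connected compact complex manifold $Y$ is Moishezon in each of the
following cases.
\begin{enumerate}
\item Some nonempty Zariski open subset carries a Hermitian metric whose
Chern holomorphic sectional curvature is at most $-1$ and which dominates
a Hermitian metric of $Y$.
\item There are hypersurfaces $H_1,\dots,H_m$ such that none of the
strata $\bigcap_{i\in I}H_i\setminus\bigcup_{j\notin I}H_j$, for
$I\subset\{1,\dots,m\}$, contains a nonconstant entire curve.
\end{enumerate}
\end{maincorollary}

The bound \eqref{eq:embedded} must be uniform up to the boundary of $U$.
We do not decide whether hyperbolicity of $U$ alone is sufficient.

\subsection{Outline of the proofs}
The overall scheme comes from earlier work. Maximizing a functional on
discs with fixed center, and varying the maximizer along a frame which is
unitary on the boundary, is the method of \cite{OAI}. Damping the frame by
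a scalar function, and the way the penalty is removed, follow
\cite[\S3.3 and \S4.2]{QT1}. Penalizing only the boundary values of the
disc, and testing the resulting volume inequality against Gauduchon
metrics, are ideas of \cite{QT2}.

On a resolution $X$ of a singular space, the discs do not form a normal
family, and no closed form is available to control their area. Three
ingredients deal with this.

First, we use a penalty $\Psi$ of H\"older type which keeps the boundary
of the disc away from $D$. Hyperbolicity shows that $\Psi$ controls the
derivative of the disc in $Y$ (Lemma~\ref{lem:speed}).

Second, we prove an approximate mean value inequality for holomorphic
sections of unit length on the boundary (Lemma~\ref{lem:mean}). Applied
to the generators of the blown-up ideal, it transfers the control from $Y$
to $X$. Applied to the frame, it gives a second variation bound for
$\Psi$ which is linear in $\Psi$ (Proposition~\ref{prop:hessian}).

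Third, a maximizing sequence can still reach the center of the blowup at
finitely many interior points. A local plurisubharmonic barrier on the
space of discs prevents this, and its second variation has the favorable
sign (Lemma~\ref{lem:max}).

Section~\ref{sec:volume} derives the volume inequality, and
Section~\ref{sec:big} turns it into bigness.

\section{Notation and preliminaries}\label{sec:prelim}
Compact curves are projective, so we assume $n=\dim Y\ge2$.
We keep the hypotheses of Theorem~\ref{thm:B} and the normalization
\eqref{eq:embedded} through \S\ref{sec:proofB}.

\subsection{The resolution}\label{sec:resolution}
A \emph{chart} of $Y$ is a closed embedding of an open subset in a
Euclidean ball. Smooth functions and Hermitian forms on $Y$ are locally
restrictions of such objects from the ball.

The compact space $Y$ can be resolved by finitely many blowups \cite{BM},
and their composition is the blowup of one coherent ideal
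\cite[Lemma~4]{HR}. We begin by blowing up the union of the singular locus
and the given analytic subset, and include its ideal as a factor. This
gives a nonzero coherent ideal $\mathcal I$ for which
$X=\operatorname{Bl}_{\mathcal I}Y$ is smooth and whose zero set $S$
contains both sets. Write $\mathcal I\mathcal O_X=\mathcal O_X(-D)$.
Since \eqref{eq:embedded} passes to smaller open sets, we may take
\[
 U=Y\setminus S=X\setminus\operatorname{Supp}D .
\]
We omit pullbacks from $Y$ to $X$ from the notation.

Cover $Y$ by finitely many charts with tuples $\gamma^a$ of generators of
$\mathcal I$. Choose smooth functions $\chi_a\ge0$ compactly supported in
these charts and without common zeros, and put
\[
 \Gamma=(\chi_a\gamma^a)_a:Y\to\C^M,\qquad \sigma=|\Gamma|.
\]
Scale the $\chi_a$ so that $\sigma\le1$. Near a point where $\chi_a>0$,
the other tuples are holomorphic matrix multiples of $\gamma=\gamma^a$.
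Hence, locally,
\begin{equation}\label{eq:Gamma}
 \Gamma(x)=\iota(x)\gamma(x),
\end{equation}
where $\iota$ is a smooth injective matrix function on an open set of the
ambient ball.

On $X$ we have locally $\gamma=s\tilde\gamma$, where $s$ defines $D$ and
$\tilde\gamma$ has no zeros. Thus $\theta=\ddb\log\sigma^2$ extends from
$U$ to a smooth form on $X$ in the class $-2\pi c_1(D)$. The form
$\ddb\log|\iota(x)\xi|^2$ is positive in the projective directions
$[\xi]$, and $(x,[\tilde\gamma])$ locally embeds $X$. Therefore
\[
 \omega_X=\theta+C_0\omega
\]
is a Hermitian form on $X$ when $C_0$ is large.

For a Hermitian metric $\beta$ on $X$, let
$\Ric_\beta=-\ddb\log\det\beta$ and put
\begin{equation}\label{eq:alpha}
 \alpha_\beta=-\Ric_\beta-n\theta\in2\pi c_1(K_X+nD).
\end{equation}
On $U$, this is minus the Chern--Ricci form of $\sigma^{-2}\beta$.
We write $\Delta_\beta=\tr_\beta\ddb$.

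Fix a smooth embedding $F:X\to\R^N$ and set
\[
 \Phi(x,x')=\frac{|F(x)-F(x')|^2}{\sigma(x)\sigma(x')}\qquad(x,x'\in U).
\]
In two-point formulas a prime denotes the value at the second point.
We have $|\Gamma-\Gamma'|\le C|F-F'|$ and
$|\Gamma-\Gamma'|^2=(\sigma-\sigma')^2
+\sigma\sigma'|\Gamma/\sigma-\Gamma'/\sigma'|^2$. Consequently,
\begin{equation}\label{eq:Phi}
 |F-F'|^2+\Bigl|\log\frac\sigma{\sigma'}\Bigr|^2
 +\frac{(\sigma-\sigma')^2}{\sigma\sigma'}
 +\Bigl|\frac\Gamma\sigma-\frac{\Gamma'}{\sigma'}\Bigr|^2\le C\Phi .
\end{equation}

\subsection{Disc integrals}
On the unit disc $\D$ put $y=1-|z|^2$ and $d\mu=y^{-2}dS$, where $dS$ is
Euclidean area. Let $m_z$ be harmonic measure on $\partial\D$ at $z$. For
a vector-valued function $u\in L^2(\partial\D)$, set
\[
 \langle u\rangle_z=\int u\,dm_z,\qquad
 \Var_zu=\langle|u|^2\rangle_z-|\langle u\rangle_z|^2
 =\frac12\iint|u(\zeta)-u(\zeta')|^2\,dm_z\,dm_z .
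\]
For a function $v$ on $\D$, define
\[
 \G v(z)=\frac1\pi\int_\D\log\Bigl|\frac{1-\bar wz}{z-w}\Bigr|^2v(w)\,d\mu(w),
 \qquad \|v\|^2=\int_\D v^2y^{-1/2}\,d\mu .
\]
Note that $\|y\|<\infty$. Green's formula reads
$\langle u\rangle_z-u(z)=\G(y^2u_{z\bar z})(z)$. For a holomorphic disc
$f$ and a real $(1,1)$-form $q$, write
\[
 P_q=\G\bigl(y^2q(f_z,f_z)\bigr),
\]
where $q(\cdot,\cdot)$ is the Hermitian form given by the coefficients
of $q$.

\begin{lemma}\label{lem:disc}
The following hold.
\begin{enumerate}
\item $\G(y^a)\le C_ay^a$ for $0<a<1$.
\item $\|\G v\|\le C\|v\|$ and $|\G v(0)|\le C\|v\|$.
\item $y|\nabla\langle u\rangle_z|\le C(\Var_zu)^{1/2}$ and
$\Var_zu\le C\|\Var u\|y^{1/4}$. In particular, if $\|\Var u\|<\infty$,
then $u$ is H\"older continuous with exponent $1/8$ and constant
$C\|\Var u\|^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $-y^2(y^a)_{z\bar z}\ge a(1-a)y^a$, which gives (1).
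By Cauchy--Schwarz, $(\G v)^2\le\G(y^{3/4})\,\G(v^2y^{-3/4})$.
Symmetry of the Green kernel then gives
\[
 \|\G v\|^2\le C\int y^{1/4}\G(v^2y^{-3/4})\,d\mu
 =C\int v^2y^{-3/4}\G(y^{1/4})\,d\mu\le C\|v\|^2 .
\]
The bound at $0$ is Cauchy--Schwarz. The gradient estimate is clear at
$z=0$ and is M\"obius invariant. By Harnack's inequality, $\Var_wu$ is
comparable to $\Var_zu$ on the pseudohyperbolic disc of radius $1/2$ about
$z$. Integrating over this disc gives the second bound in (3). H\"older
continuity follows by integrating the gradient.
\end{proof}

\subsection{Results from the literature}\label{sec:cited}
Besides standard facts, we use the following theorems.
\begin{enumerate}
\item[(F)] \cite[Theorem~1.2]{For}. Let $f:\overline\D\to U$ be
continuous and holomorphic in $\D$. Then a neighborhood of its graph in
$\C\times U$ is biholomorphic to an open subset of $\C\times\C^n$ by a
map preserving the first coordinate.
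\item[(WM)] \cite[Theorem~7.13]{WM}. A continuous positive definite
matrix function on $\partial\D$ equals $A^*A$ almost everywhere, where $A$
and $A^{-1}$ are bounded holomorphic matrix functions on $\D$.
\item[(P)] \cite[Theorem~1.3]{Pop}. If $L$ is a holomorphic line bundle
on a compact complex $n$-fold and $T\in c_1(L)$ is a closed positive
current, then $\vol(L)\ge\int T_{\rm ac}^n$.
\item[(QT)] \cite[Theorem~B]{QT2}. An irreducible compact complex space
in class $\mathcal C$ is of general type if it has a holomorphic map to a
compact hyperbolic space which is generically finite onto its image.
\end{enumerate}
The last result is needed only for the general type assertions.

\section{Estimates from the boundary values}\label{sec:boundary}
Fix a point $p\in U$ and a Hermitian metric $\beta$ on $X$. Constants $C$
and $c$ may depend on these and on the data of \S\ref{sec:resolution},
but never on the disc. For a continuous map $f:\overline\D\to U$ which is
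holomorphic in $\D$, put
\[
 v_f(z)=\iint\Phi\bigl(f(\zeta),f(\zeta')\bigr)\,dm_z(\zeta)\,dm_z(\zeta'),
 \qquad \Psi(f)=\|v_f\|^2,\qquad e_f=y^2|f_z|_\omega^2 .
\]
By \eqref{eq:embedded} and M\"obius invariance, $e_f\le1$. Let
$\mathscr D$ be the set of such maps with $f(0)=p$ and $\Psi(f)<\infty$.
As in Lemma~\ref{lem:disc}, Harnack's inequality gives
$v_f\le C\Psi(f)^{1/2}y^{1/4}$.

\subsection{The derivative in \texorpdfstring{$Y$}{Y}}
\begin{lemma}\label{lem:speed}
Every $f\in\mathscr D$ satisfies
\begin{equation}\label{eq:speed}
 \|e_f\|^2+\|P_\omega\|^2+P_\omega(0)^2\le C(1+\Psi(f)).
\end{equation}
If $\Psi(f)\le A$, then $e_f\le C_Ay^{1/4}$.
\end{lemma}
\begin{proof}
Using finitely many charts, choose $r>0$ such that each $q\in Y$ lies in
a chart where the closed Euclidean ball $B_q(3r)\subset Y$ is compact and
$\omega$ is uniformly comparable to the Euclidean metric. For a closed arc
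$I\subsetneq\partial\D$, put $h(z)=m_z(\partial\D\setminus I)$ and
$\Omega_t=\{h<t\}$.

\emph{Step 1. There is $\varepsilon\in(0,r)$, independent of $f,I,q$,
such that $f(I)\subset B_q(\varepsilon)$ implies
$f(\Omega_{1/2})\subset B_q(r)$.}
The sets $\Omega_t$ shrink to $I$ as $t\downarrow0$, so
$f(\Omega_t)\subset B_q(r)$ for small $t$. Suppose that this inclusion
holds for some $t\le1/2$. In the upper half-plane with $I$ the positive
axis, $h=\arg/\pi$. For $0<c\le1/2$, every point of $\Omega_{(1+c)t}$ is
therefore within hyperbolic distance $O(c)$ of $\Omega_t$, uniformly in
$t$. Since $e_f\le1$, a fixed small $c$ gives
$f(\Omega_{(1+c)t})\subset B_q(2r)$. The function $\log|f-q|$ is
subharmonic on this domain, and the two-constants theorem yields
\[
 |f-q|\le2r\Bigl(\frac\varepsilon{2r}\Bigr)^{c/3}
 \quad\text{on }\Omega_{(1+c/2)t}.
\]
Choose $\varepsilon$ so that the right side is at most $r$. The inclusion
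then passes from $t$ to $(1+c/2)t$, and iteration proves the claim.

\emph{Step 2. A pointwise bound.}
Choose $\varepsilon_0>0$ such that, for $x,q\in U$, the inequality
$|F(x)-F(q)|\le\varepsilon_0$ implies $x\in B_q(\varepsilon)$. For
$\zeta\in\partial\D$, let $\ell(\zeta)$ be the largest $\ell\le1$ such
that $|F\circ f-F(f(\zeta))|\le\varepsilon_0$ on
$I=\{\zeta e^{i\tau}:|\tau|\le\ell\}$. We claim that
\begin{equation}\label{eq:pointwise}
 e_f(z)\le C\bigl(v_f(z)+\min\{1,y/\ell(\zeta)\}\bigr)
 \qquad(z=|z|\zeta).
\end{equation}
Since $e_f\le1$, we may assume that $y/\ell$ is small. Then
$h(z)\le Cy/\ell$ is small, and the pseudohyperbolic disc of radius $1/2$
about $z$ lies in $\Omega_{1/2}$. For $\zeta'\in I$, Step~1 with
$q=f(\zeta)$ and the maximum principle give
\[
 |f(w)-f(\zeta')|^2\le\int_I|f-f(\zeta')|^2\,dm_w+8r^2h(w)
 \qquad(w\in\Omega_{1/2}).
\]
By the inequalities of Harnack and Cauchy, $e_f(z)$ is bounded by a
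constant times the right side at $w=z$. Average over $\zeta'\in I$ with
respect to $m_z$. The chart coordinates are Lipschitz functions on $X$,
so \eqref{eq:Phi} gives \eqref{eq:pointwise}.

\emph{Step 3. Integration.}
Radial integration gives
$\|\min\{1,y/\ell\}\|^2\le C\int\ell^{-3/2}|d\zeta|$. Suppose that
$\ell=\ell(\zeta)<1$. Then $|F(f(\zeta'))-F(f(\zeta))|=\varepsilon_0$
for some $\zeta'\in I$. Join $\zeta$ to $\zeta'$ by two radial segments of
length $\ell/2$ and a circular arc. If $v_f\le\kappa(y/\ell)^{1/8}$ along
this path, the gradient bound of Lemma~\ref{lem:disc}(3) gives
$\varepsilon_0\le C\sqrt\kappa$. Hence $v_f\ge c(y/\ell)^{1/8}$ at some
point of the path. By Harnack's inequality,
\[
 \ell^{-1/4}\le C\int_{|w-\zeta|\le C\ell}v_f^2y^{-1/4}\,d\mu,
 \qquad\text{so}\qquad
 \ell^{-3/2}\le C\int_\D\frac{v_f^2y^{-1/4}}{|w-\zeta|^{5/4}}\,d\mu(w).
\]
Since $\int|w-\zeta|^{-5/4}|d\zeta|\le Cy(w)^{-1/4}$, it follows that
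$\int\ell^{-3/2}|d\zeta|\le C(1+\Psi(f))$. This bounds $\|e_f\|$, and
Lemma~\ref{lem:disc}(2) bounds $P_\omega=\G e_f$.

Finally, if $\Psi(f)\le A$, then H\"older continuity of $F\circ f$ on the
circle gives $\ell\ge c_A>0$. The last assertion now follows from
\eqref{eq:pointwise}.
\end{proof}

\subsection{An approximate mean value inequality}
We use the next lemma for $(Z,\kappa)=(Y,\omega)$ and for
$(Z,\kappa)=(X,\omega_X)$. In each case fix finitely many smooth injective
matrix functions $\iota$, each defined near a compact subset of a chart of
$Z$. Call a map $w:\D\to\C^M$ \emph{admissible along $f$} if near each
point it has the form $\iota(f)\xi$, where $\xi$ is holomorphic and
nonzero, $\iota$ is one of these matrices, and $f$ takes values in the
corresponding compact set.

\begin{lemma}\label{lem:mean}
Let $f\in\mathscr D$. Let $w$ be bounded and admissible along $f$, with
nontangential limits of length one almost everywhere. Then
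$\log|w(z)|^2\le CP_\kappa(z)$. Moreover, wherever $P_\kappa(z)\le1$,
\begin{align}
 \Var_zw&\le3(1-|w(z)|)+CP_\kappa(z),\label{eq:mean1}\\
 1-|w(z)|&\le2\Var_zw+CP_\kappa(z).\label{eq:mean2}
\end{align}
\end{lemma}
\begin{proof}
The expression $|\iota(x)\xi|^2$ is a smooth Hermitian metric on a trivial
bundle. The same is true of
\[
 (\xi_0,\xi)\longmapsto|\xi_0|^2+|\iota(x)\xi-\xi_0a|^2\qquad(a\in\C^M),
\]
and the curvatures of these metrics are uniformly bounded for $|a|\le2$.
Evaluate them on the holomorphic sections $\xi$ and $(1,\xi)$. The
standard curvature inequality gives
\[
 (\log|w|^2)_{z\bar z}\ge-C|f_z|_\kappa^2,\qquad
 \bigl(\log(1+|w-a|^2)\bigr)_{z\bar z}\ge-C|f_z|^2_\kappa .
\]
Apply Green's formula on an exhaustion of $\D$ by discs. The first
inequality gives the first assertion. The second, together with Jensen's
inequality, gives
\[
 1+|w(z)-a|^2\le e^{CP_\kappa(z)}
 \bigl(2+|a|^2-2\operatorname{Re}(\langle w\rangle_z\cdot\bar a)\bigr).
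\]
Expand the left side and maximize over $|a|\le2$. For $P_\kappa(z)\le1$
we obtain
\[
 4|w(z)-\langle w\rangle_z|\le1-|w(z)|^2+CP_\kappa(z)
 \le2(1-|w(z)|)+CP_\kappa(z).
\]
Thus $1-|\langle w\rangle_z|$ differs from $1-|w(z)|$ by at most
$\frac12(1-|w(z)|)+CP_\kappa(z)$. Since
$\Var_zw=1-|\langle w\rangle_z|^2$ lies between $1-|\langle w\rangle_z|$
and twice this number, both estimates follow.
\end{proof}

For $f\in\mathscr D$, the function $\log\sigma\circ f$ is H\"older
continuous on the circle, by \eqref{eq:Phi} and Lemma~\ref{lem:disc}(3).
Let $\psi$ be its conjugate function, and let $b$ be the outer function
with boundary values $(\sigma\circ f)e^{i\psi}$. It is continuous and
nonzero on $\overline\D$. The real and imaginary parts of $\log b$ have
equal variances, so
\begin{equation}\label{eq:psi}
 \Var_z\psi=\Var_z(\log\sigma\circ f)\le Cv_f(z).
\end{equation}

\begin{lemma}[Green area on the resolution]\label{lem:area}
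Every $f\in\mathscr D$ satisfies
\[
 \min\{1,P_{\omega_X}\}\le C(v_f+P_\omega),\qquad
 P_{\omega_X}(0)+|\langle\log\sigma\circ f\rangle_0|\le C(1+\Psi(f))^{1/2}.
\]
\end{lemma}
\begin{proof}
The image of $f$ is compact in $U$, so $\theta$ is bounded along $f$ by a
multiple of $\omega$. Green's formula therefore applies, and gives
\begin{equation}\label{eq:Ptheta}
 P_\theta(z)=\langle\log\sigma^2\circ f\rangle_z-\log\sigma^2(f(z))
 =-\log|w(z)|^2,\qquad w=\Gamma(f)/b.
\end{equation}
By \eqref{eq:Gamma}, the map $w$ is admissible for $(Y,\omega)$. Its
boundary values are $e^{-i\psi}\Gamma/\sigma$, so \eqref{eq:Phi} and
\eqref{eq:psi} give $\Var_zw\le Cv_f(z)$. Where $v_f+P_\omega$ is small,
\eqref{eq:mean2} shows that $1-|w|\le C(v_f+P_\omega)\le1/2$. There
$P_{\omega_X}=P_\theta+C_0P_\omega\le C(v_f+P_\omega)$. Elsewhere the
first assertion is trivial.

At the center, positivity of $\omega_X$ and $\sigma\le1$ give
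$-C_0P_\omega(0)\le P_\theta(0)\le-\log\sigma^2(p)$. The second assertion
follows from \eqref{eq:speed} and \eqref{eq:Ptheta}.
\end{proof}

\subsection{Frames and second variations}
For $f\in\mathscr D$ put
\[
 d(f)=|f_z(0)|_\omega^2\in[0,1],\qquad R(f)=-P_{\alpha_\beta}(0),
 \qquad\lambda=\frac{\sigma^{2n}\omega^n}{\beta^n}(p)>0.
\]
Write $\LL=\sum_j\partial_{t_j}\partial_{\bar t_j}|_{t=0}$.

\begin{proposition}\label{prop:hessian}
Every $f\in\mathscr D$ lies in a family $f_t\in\mathscr D$, defined for
small $t\in\C^n$, jointly continuous, holomorphic in $t$, and with
$f_0=f$. The functions $d(f_t)$, $R(f_t)$ and $\Psi(f_t)$ are of class
$C^2$, and
\begin{align}
 \LL d(f_t)&\ge n\lambda^{1/n}e^{R(f)/n},\label{eq:Ld}\\
 \LL R(f_t)&=-\langle(\sigma^2\tr_\beta\alpha_\beta)\circ f\rangle_0,
 \label{eq:LR}\\
 \LL\Psi(f_t)&\le C_1(1+\Psi(f)).\label{eq:LPsi}
\end{align}
The constant $C_1$ is independent of $f$. On the circle, the variation
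fields have $\beta$-length at most one.
\end{proposition}
\begin{proof}
\emph{The frame.}
By (F), there are coordinates $(z,x)\in\C\times\C^n$ near the closed graph
of $f$. Write the graph as $x=x(z)$. By (WM), there is a holomorphic frame
$B=(B_1,\dots,B_n)$ of $f^*TX$ which is $\beta$-unitary almost everywhere
on the circle, and whose matrix is bounded with bounded inverse.

Fix a smooth complex-linear isometric embedding
$\iota:(TX,\beta)\to X\times\C^M$, and put $W_j=\iota B_j$. For every
unit vector $a\in\C^n$, the first assertion of Lemma~\ref{lem:mean}
gives $|Ba|_\beta^2\le\exp(CP_{\omega_X})$. The same argument applies to
the dual frame of $f^*T^*X$, and therefore
$|B_j|^2_\beta\ge\exp(-CP_{\omega_X})$. By \eqref{eq:mean1} and the
trivial bound $\Var W_j\le1$,
\[
 \Var W_j\le C\min\{1,P_{\omega_X}\}.
\]
Put $m=y+v_f+\sum_j\Var W_j$. Lemmas~\ref{lem:speed}
and~\ref{lem:area} give
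\begin{equation}\label{eq:m}
 \|m\|^2\le C(1+\Psi(f)).
\end{equation}
In particular, the $W_j$ are H\"older continuous on the circle. Thus $B$
extends to a continuous frame on $\overline\D$.

Set $V=bB$, which is unitary for $\sigma^{-2}\beta$ on the circle. Define
$f_t$ in the chosen coordinates by
\[
 x_t(z)=x(z)+zV(z)t.
\]
For small $t$, its image lies in a fixed compact subset of $U$. The
function $\Phi(f_t(\zeta),f_t(\zeta'))$ and its $t$-derivatives of order
at most two are bounded by a multiple, depending on $f$, of
\[
 |\zeta-\zeta'|^2+|x(\zeta)-x(\zeta')|^2+|V(\zeta)-V(\zeta')|^2 .
\]
The integral of this quantity against $m_z\otimes m_z$ is bounded by a
multiple of $m(z)$. By \eqref{eq:m} and dominated convergence,
$f_t\in\mathscr D$, and $\Psi(f_t)$ can be differentiated twice under the
integral sign.

\emph{The functionals $d$ and $R$.}
Let $e^{\varphi(z,x)}$ be the determinant of $\sigma^{-2}\beta$ in the
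coordinates $x$. Then $\ddb\varphi$ is the pullback of $\alpha_\beta$, so
\[
 R(f_t)=\varphi(0,x(0))-\langle\varphi(\zeta,x_t(\zeta))\rangle_0 .
\]
Differentiating gives \eqref{eq:LR}. The function $\log|\det V|^2$ is
harmonic and equals $-\varphi$ on the circle. Hence the Gram determinant
of $V(0)$ for $\sigma^{-2}\beta$ is $e^{R(f)}$, and its Gram determinant
for $\omega$ is $\lambda e^{R(f)}$. Since
$\LL d(f_t)=\sum_j|V_j(0)|_\omega^2$, the arithmetic--geometric mean
inequality gives \eqref{eq:Ld}.

\emph{The penalty.}
Fix $\zeta,\zeta'\in\partial\D$ and write $\Phi=Ne^{-L}$, with
$N=|F-F'|^2$ and $L=\log\sigma+\log\sigma'$. The function $\sigma$ is
Lipschitz on $X$, the form $\theta$ is smooth, and $|V_j|_\beta=\sigma$ on
the circle. Thus $|\partial_{t_j}L|+|\LL L|\le C$ at $t=0$. Put
\[
 E_j=\partial_{t_j}(F-F')=\sigma A_j-\sigma'A_j',\qquad
 A_j=\zeta e^{i\psi}\partial F(B_j).
\]
Then $|\partial_{t_j}N|\le2N^{1/2}|E_j|$, and unitarity of the frame gives
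\[
 \LL N=2\sum_j|E_j|^2
 +2(F-F')\cdot\bigl(\sigma^2\Delta_\beta F-(\sigma^2\Delta_\beta F)'\bigr)
 \le2\sum_j|E_j|^2+CN.
\]
With $\Xi=\sum_j|E_j|^2/(\sigma\sigma')$, it follows that
\begin{equation}\label{eq:twopoint}
 \LL\Phi\le C(\Phi+\Xi),\qquad
 \sum_j|\partial_{t_j}\Phi|^2\le C\Phi(\Phi+\Xi).
\end{equation}
The $A_j$ are uniformly bounded, so
$|E_j|\le C|\sigma-\sigma'|+\min\{\sigma,\sigma'\}|A_j-A_j'|$. Also,
$\partial F(B_j)$ is obtained from $W_j$ by a fixed smooth matrix function
on $X$. By \eqref{eq:Phi},
\[
 \Xi\le C\Bigl(\Phi+|\zeta-\zeta'|^2+|\psi-\psi'|^2
 +\sum_j|W_j-W_j'|^2\Bigr).
\]
Integrate against $m_z\otimes m_z$, using \eqref{eq:psi} and
$\Var_z\zeta=y$. Then \eqref{eq:twopoint} and Cauchy--Schwarz give
$\LL v_{f_t}\le Cm$ and $\sum_j|\partial_{t_j}v_{f_t}|^2\le Cm^2$ at
$t=0$. Hence $\LL(v_{f_t}^2)\le Cm^2$, and \eqref{eq:LPsi} follows from
\eqref{eq:m}.
\end{proof}

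\section{Maximizing discs and the volume inequality}\label{sec:volume}
For $0<\delta\le1$ put
\[
 J_\delta=d+R-\delta\Psi,\qquad M_\delta=\sup_{\mathscr D}J_\delta .
\]
Lemma~\ref{lem:area} gives $|R|\le C(1+\Psi)^{1/2}$. Thus $M_\delta$ is
finite, and $\Psi$ is bounded on the set $\{J_\delta\ge M_\delta-1\}$.
The constant disc shows that $M_\delta\ge0$.

\subsection{Compactness and an interior barrier}
\begin{lemma}\label{lem:compact}
A sequence $f_k\in\mathscr D$ with $\Psi(f_k)$ bounded has a subsequence
converging uniformly to a map $f:\overline\D\to Y$ which is holomorphic in
$\D$. The set $f^{-1}(S)$ is a finite subset of $\D$. If it is empty, then
$f\in\mathscr D$ and $\limsup J_\delta(f_k)\le J_\delta(f)$ along the
subsequence.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:speed}, $|\partial_zf_k|_\omega\le C'y^{-7/8}$ with $C'$
independent of $k$. The maps $f_k:\overline\D\to Y$ are therefore
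equicontinuous. On the circle, $\log\sigma\circ f_k$ has bounded
oscillation by Lemma~\ref{lem:disc}(3), and bounded mean by
Lemma~\ref{lem:area}. Hence a limit $f$ maps the circle into $U$, and the
analytic set $f^{-1}(S)$ is compact in $\D$, so finite.

If this set is empty, the $f_k$ eventually lie in one compact subset of
$U$, where $\alpha_\beta$ is bounded by a multiple of $\omega$. The
derivative bound and dominated convergence give $R(f_k)\to R(f)$. Also
$d(f_k)\to d(f)$, and $\Psi(f)\le\liminf\Psi(f_k)$ by Fatou's lemma.
\end{proof}

The supremum $M_\delta$ need not be attained, since a limit can meet $S$.
The following substitute is sufficient.

\begin{lemma}\label{lem:max}
For every $\eta\in(0,1]$ there is $f\in\mathscr D$ such that
\[
 J_\delta(f)\ge M_\delta-\eta,\qquad\LL J_\delta(f_t)\le\eta,
\]
where $f_t$ is the family of Proposition~\ref{prop:hessian}.
\end{lemma}
\begin{proof}
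Take a maximizing sequence $f_k$ converging to $f_\infty$ as in
Lemma~\ref{lem:compact}. About each of the finitely many points
$a\in f_\infty^{-1}(S)$, choose a small closed disc $\D_a\subset\D$ which
$f_\infty$ maps into a chart with generators
$\gamma=(\gamma_1,\dots,\gamma_l)$ of $\mathcal I$. These generators do
not all vanish identically along $f_\infty$. We can therefore arrange
that $\gamma_1\circ f_\infty$ has no zero on $\partial\D_a$.

Let $\mathscr N$ be the set of continuous maps $\overline\D\to Y$ which
are holomorphic in $\D$ and within uniform distance $r_1$ of $f_\infty$.
Choose $r_1>0$ so small that the following hold for every
$f\in\mathscr N$. The map $f$ avoids $S$ outside the discs $\D_a$. It
sends each $\D_a$ into a fixed compact subset of the chosen chart.
Finally, $\gamma_1\circ f$ has no zero on $\partial\D_a$. Define
\[
 \varrho(f)=\sum_a\ \sum_{\substack{z\in\D_a\\ \gamma_1(f(z))=0}}
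 \log|\gamma(f(z))|^2,
\]
counting zeros with multiplicity. After scaling the generators,
$\varrho\le0$. Continuity of zeros shows that
$\varrho:\mathscr N\to[-\infty,0]$ is continuous. It is finite exactly
when $f$ avoids $S$.

Along a holomorphic family in $\mathscr N\cap\mathscr D$, the function
$\varrho$ is plurisubharmonic. Indeed, outside a proper analytic set of
parameters the zeros are locally holomorphic functions, so each summand is
plurisubharmonic. Continuity extends the property across that set.

To localize the problem, put
\[
 Q(f)=\langle|F\circ f-F\circ f_\infty|^2\rangle_0 .
\]
The families of Proposition~\ref{prop:hessian} satisfy $\LL Q\le C_2$,
with $C_2>0$ independent of the disc. Let $J'=J_\delta-\eta Q/C_2$. Then
$J'(f_k)\to M_\delta$. We claim that there is $\eta_1\in(0,\eta]$ such
that every $f\in\mathscr D$ with $J'(f)\ge M_\delta-\eta_1$ is within
distance $r_1/2$ of $f_\infty$. Indeed, along any sequence with
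$J'\to M_\delta$, the penalty $\Psi$ is bounded and $Q\to0$. Every limit
given by Lemma~\ref{lem:compact} has the boundary values of $f_\infty$.
By boundary uniqueness in a chart and the identity theorem, it equals
$f_\infty$. This proves the claim.

Fix $k$ with $J'(f_k)>M_\delta-\eta_1$. Since $\varrho(f_k)$ is finite,
there is $\epsilon>0$ such that
$J'(f_k)+\epsilon\varrho(f_k)>M_\delta-\eta_1$. A maximizing sequence for
$J'+\epsilon\varrho$ on $\mathscr N\cap\mathscr D$ eventually satisfies
\[
 J'\ge M_\delta-\eta_1,\qquad\varrho\ge-\eta_1/\epsilon .
\]
Let $f$ be a limit of this sequence. Then $\varrho(f)$ is finite, so $f$
avoids $S$. By Lemma~\ref{lem:compact}, $f$ lies in $\mathscr D$ and
attains the maximum. In particular, $J_\delta(f)\ge M_\delta-\eta$, and
$f$ is within distance $r_1/2$ of $f_\infty$.

For small $t$, the disc $f_t$ thus remains in $\mathscr N\cap\mathscr D$,
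and
\[
 J'(f_t)-J'(f)\le-\epsilon\bigl(\varrho(f_t)-\varrho(f)\bigr).
\]
The right side has nonpositive average on small spheres about $t=0$.
Hence $\LL J'(f_t)\le0$, and so $\LL J_\delta(f_t)\le\eta$.
\end{proof}

\subsection{Removing the penalty}
\begin{proposition}[Volume inequality]\label{prop:volume}
If a Hermitian metric $\beta$ on $X$ satisfies
$\tr_\beta\alpha_\beta\le1$, then
\[
 \beta^n\ge n^n\nu,\qquad\text{where }\nu=e^{-1}\sigma^{2n}\omega^n .
\]
\end{proposition}
\begin{proof}
It suffices to prove the inequality at the arbitrary point $p\in U$. Let
$f$ be the disc of Lemma~\ref{lem:max} for $\eta=\delta$. Since
$\sigma\le1$, equation \eqref{eq:LR} gives $\LL R\ge-1$. By
\eqref{eq:Ld} and \eqref{eq:LPsi},
\begin{equation}\label{eq:key}
 n\lambda^{1/n}e^{R(f)/n}\le1+\delta+C_1\delta(1+\Psi(f)).
\end{equation}
From $J_\delta(f)\ge-\delta$ and $d\le1$ we get
\begin{equation}\label{eq:lower}
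 0\le\delta\Psi(f)\le R(f)+1+\delta .
\end{equation}
Thus $e^{R(f)/n}$ is bounded by a fixed affine function of $R(f)$. It
follows that $R(f)$, and hence $M_\delta\le R(f)+2$, is bounded above
independently of $\delta$. As $\delta\downarrow0$, the numbers $M_\delta$
increase to $M_0=\sup_{\mathscr D}(d+R)$, which is therefore finite.
Consequently
\[
 \delta\Psi(f)\le M_0-M_\delta+\delta\longrightarrow0 .
\]
Passing to the limit in \eqref{eq:key} and using \eqref{eq:lower}, we
obtain $n\lambda^{1/n}e^{-1/n}\le1$. This is the required inequality.
\end{proof}

\section{Bigness and completion of the proofs}\label{sec:big}
Fix one form $\alpha$ of the type \eqref{eq:alpha}. Recall that a
Hermitian metric $g$ is Gauduchon if $\partial\bar\partial g^{n-1}=0$,
and that such metrics exist on $X$ \cite{Gau}.

\subsection{Gauduchon degrees}
\begin{lemma}\label{lem:degree}
Every Gauduchon metric $g$ on $X$ satisfies
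\[
 \int_X\alpha\wedge g^{n-1}\ge\int_X(\nu/g^n)^{1/n}g^n .
\]
\end{lemma}
\begin{proof}
Put $s=\tr_g\alpha_g$, so that $\int sg^n=n\int\alpha\wedge g^{n-1}$.
Let $\kappa\ge0$ be any constant for which the mean $c$ of $s+\kappa$ is
positive. Since $g$ is Gauduchon, the equation $n\Delta_gu_0+s+\kappa=c$
has a smooth solution. For a large constant $A$, the functions $u_0-A$
and $u_0+A$ are a subsolution and a supersolution of
\[
 n\Delta_gu+s+\kappa=e^u .
\]
This equation therefore has a smooth solution $u$. The metric
$\beta=e^ug$ satisfies
$\tr_\beta\alpha_\beta=e^{-u}(s+n\Delta_gu)\le1$, so
Proposition~\ref{prop:volume} gives $e^u\ge n(\nu/g^n)^{1/n}$.
Integrating the equation yields
\[
 \int_X(s+\kappa)g^n\ge n\int_X(\nu/g^n)^{1/n}g^n>0 .
\]
If $\int sg^n\le0$, we could choose $\kappa$ to make the left side
arbitrarily small. Hence $\int sg^n>0$, and we may take $\kappa=0$.
\end{proof}

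\subsection{Proof of Theorem~\ref{thm:B}}\label{sec:proofB}
We use a Hahn--Banach argument of the kind introduced by Lamari
\cite{Lam}. Let $\mathscr C$ be the set of Hermitian forms $\tau$ on $X$
with $\tau^n\ge\nu$. It is convex by Minkowski's determinant inequality.
We claim that $\alpha$ lies in the weak closure of
$\mathscr C+\ddb C^\infty(X,\R)$.

Otherwise there is a smooth real $(n-1,n-1)$-form $\Omega$ such that
\begin{equation}\label{eq:separate}
 \int\alpha\wedge\Omega
 <\inf_{\tau\in\mathscr C,\ u}\int(\tau+\ddb u)\wedge\Omega .
\end{equation}
Finiteness of the infimum forces $\partial\bar\partial\Omega=0$. It also
forces $\Omega\ge0$, because $\mathscr C$ is stable under adding
semipositive forms. Fix a Gauduchon metric $g_0$. For $\epsilon>0$, the
positive form $\Omega+\epsilon g_0^{n-1}$ is the $(n-1)$-st power of a
Gauduchon metric $g$. The set $\mathscr C$ contains $\rho g$ for every
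smooth $\rho>(\nu/g^n)^{1/n}$. By Lemma~\ref{lem:degree},
\[
 \int\alpha\wedge(\Omega+\epsilon g_0^{n-1})
 \ge\inf_{\tau\in\mathscr C}\int\tau\wedge g^{n-1}
 \ge\inf_{\tau\in\mathscr C}\int\tau\wedge\Omega .
\]
Letting $\epsilon\downarrow0$ contradicts \eqref{eq:separate}, and proves
the claim.

Choose a net $\tau_i+\ddb u_i\to\alpha$ with $\tau_i\in\mathscr C$. The
masses $\int\tau_i\wedge g_0^{n-1}$ converge, so a subnet of the $\tau_i$
converges to a positive current $T$. The operator $\ddb$ has closed range
on the distributions of a compact manifold. Thus $T$ is closed and lies in
the class of $\alpha$.

The determinant bound passes to the limit as in \cite[\S3.4]{QT1}. Work
in a coordinate chart, and let $\nu_0$ be the density of $\nu$, normalized
so that $\det\tau_i\ge\nu_0$. For every constant matrix $H>0$ with
$\det H=1$, we have $\tr(H\tau_i)\ge n\nu_0^{1/n}$. This linear inequality
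holds for $T$, and therefore for its absolutely continuous part almost
everywhere. Taking the infimum over a countable dense set of such $H$
gives $T_{\rm ac}^n\ge\nu$. By (P),
\begin{equation}\label{eq:volume}
 \vol(K_X+nD)\ge\frac1{e(2\pi)^n}\int_X\sigma^{2n}\omega^n>0 .
\end{equation}
So $X$ carries a big line bundle and is Moishezon. The same holds for the
bimeromorphic space $Y$.\qed

\subsection{Proofs of Theorem~\ref{thm:A} and the corollaries}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Brody's theorem, \eqref{eq:embedded} holds with $U=Y$.
Theorem~\ref{thm:B} shows that $Y$ is Moishezon, hence in class
$\mathcal C$. Apply (QT) to the identity map.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:1}]
In (1), the image of $Z$ is an irreducible compact hyperbolic space of
dimension $\dim Z$. It is Moishezon by Theorem~\ref{thm:A}. Pulling back
meromorphic functions shows that $Z$ is Moishezon, and (QT) applies.

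Holomorphic images of Moishezon spaces are Moishezon \cite[\S3]{Ueno},
which gives one direction of (2). For the other, let $Z'\to Z$ be a
projective modification and put $k=\dim Z$. Let $\Sigma$ be a compact
Riemann surface of genus two, and choose finite surjective maps from $Z'$
and $\Sigma^k$ to $\mathbb P^k$. Some irreducible component of their fiber
product surjects onto $Z'$. This component is finite over $\Sigma^k$, so
it is hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2}]
In (1), the Ahlfors--Schwarz lemma gives \eqref{eq:embedded}. In (2), the
complement of $\bigcup H_i$ is hyperbolically embedded by Green's theorem
\cite{Green}. In both cases Theorem~\ref{thm:B} applies.
\end{proof}

\subsection{Projectivity can fail}
\begin{proposition}\label{prop:sharp}
There is a normal compact hyperbolic surface which is not projective.
\end{proposition}
\begin{proof}
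Let $Y_0$ be a normal Moishezon surface which is not projective
\cite{Grauert}. The proof of Corollary~\ref{cor:1}(2), followed by
normalization, gives a normal compact hyperbolic surface $Z$ mapping onto
$Y_0$. Let $Z\to Y\to Y_0$ be the Stein factorization. Then $Y$ is normal,
and $Z\to Y$ is an isomorphism outside finitely many points of $Y$. A
nonconstant entire curve in $Y$ would lift to $Z$, so $Y$ is hyperbolic.
If $Y$ had an ample line bundle, its norm under the finite surjection
$Y\to Y_0$ would be ample on the normal surface $Y_0$. Thus $Y$ is not
projective.
\end{proof}

\end{document}
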